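\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\mc}{\mathcal}
\newcommand{\bw}{\operatorname{bw}}
\newcommand{\lw}{\operatorname{lw}}
\newcommand{\real}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\title{Approximating Rank-Width and Branch-Width in Polynomial Time via Bisubmodular Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, a deterministic polynomial-time approximation algorithm is given for the rank-width of a graph and, more generally, for the branch-width of any connectivity function. If there are $n$ elements and the optimal width is $k$, the algorithm returns a decomposition of width $O(k+k^2/\log n)$. Earlier algorithms that guarantee a width polynomial in $k$ take time at least exponential in $k$.
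The guarantee is shown to be optimal in the oracle model, up to a constant factor, even for matroids and randomized algorithms.
The algorithm represents each cut by a node-flow under bisubmodular capacity constraints, and it decides whether the cut can be improved by attempting to route polynomially many demands.
The results are extended to linear rank-width, matroid path-width and the trellis-width of a linear code, where an ordering of width $O(\ell^2)$ is found in polynomial time if the optimum is $\ell$.
\end{abstract}

\section{Introduction}

The subject of this paper is the decomposition of a finite set along cuts of small value. The value of a cut is given by a {\em connectivity function}, i.e., a symmetric submodular function. The set is split recursively into single elements, and the {\em branch-width} is the least $k$ for which this can be done with cuts of value at most $k$ \cite{RS91,OS06}. The rank-width of a graph and the branch-width of a matroid are the main examples. Both are NP-hard to compute (see \cite{Oum17}). For the older parameter tree-width, a decomposition of width $O(k\sqrt{\log k})$ can be found in polynomial time \cite{FHL08}. The question considered here is whether, for rank-width and for branch-width in general, polynomial time suffices to reach a width that is {\em any} polynomial in $k$.

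In \cite{OS06}, rank-width was introduced, and a constant-factor approximation running in time $2^{O(k)}n^{O(1)}$ was given for connectivity functions on $n$ elements. This is polynomial time when $k=O(\log n)$. If an arbitrary decomposition is returned for larger $k$, the resulting polynomial-time algorithm guarantees width $2^{O(k)}$. No guarantee subexponential in $k$ appears to have been known in polynomial time, even for rank-width.

In \cite{Oum08,FK22}, the dependence on $n$ was improved for rank-width. In \cite{KO26}, an optimal decomposition of any connectivity function was computed in time $2^{O(k^2)}n^{O(1)}$. All of these algorithms are at least exponential in $k$.

In \cite{SF11}, the problem of finding a single sparse or balanced cut of a submodular function was studied. Randomized algorithms with ratio $O(\sqrt{n/\log n})$ were obtained by minimizing the function after subtracting randomly signed weights, and matching oracle lower bounds were proved. These ratios are polynomial in $n$, however small the optimum is.

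In \cite{Kas08}, the linear version of the problem, in which the elements are arranged in a sequence, was shown to be NP-hard for matroids and for linear codes. For a code it is the problem of permuting the coordinates to minimize the state complexity of the trellis. A fixed-parameter algorithm over finite fields was given in \cite{JKO17}, and an algorithm for connectivity functions that is polynomial for each fixed width was given in \cite{Nag12}.

In this paper, the question above is answered affirmatively. The first main result is an algorithm that finds a decomposition of width at most $9k+122k^2/t$ in time $2^tn^{O(1)}$, for any chosen $t\geq1$. With $t=\lceil\log n\rceil$ it runs in polynomial time. The second result is that this tradeoff between time and width is optimal in the oracle model, up to constant factors in the width and in the exponent. The third result is a polynomial-time algorithm for the linear version, whose approximation ratio is $O(k)$.

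The approach is phrased in the language of the work of Raja and Viswanath on relay networks \cite{RV10}. There, exponentially many cut conditions are summarized by a {\em node-flow}, which assigns one number to each node, and this allows the network to be handled one layer at a time. Here a node-flow is used to summarize the part of the ground set that has already been separated off. The flow is then split into supplies and demands according to a pattern of signs. If these cannot be routed, a minimum cut extends the decomposition. If they can be routed for every pattern in a short explicit list, the branch-width must be large. The reason is that a flow of value $W$ leaves, for some pattern, an imbalance of order $\sqrt{W}$ on one side of any balanced cut, and this imbalance has to cross the cut.

Several other ingredients are borrowed. The top-down recursion and its uncrossing step are those of \cite{OS06}, where all sign patterns are in effect tried. The use of a square-root imbalance to expose a small cut is due to \cite{SF11}; what is added here is that the signs are placed on an integral flow, so that the loss depends on $k$ in place of $n$. The lower bound uses the indistinguishability method of \cite{SF11}, with a different family of instances, since a whole decomposition has to be hidden. The result on the linear version is the analog for connectivity functions of a theorem on the path-width of graphs in \cite{GJNW}.

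The plan of the paper is the following. Section~\ref{sec:bw} defines the problem, states the guarantee of the algorithm and gives the lower bound. Section~\ref{sec:flow} develops the flows and derives the algorithm from them. Linear layouts are treated in Section~\ref{sec:linear}. Section~\ref{sec:special} specializes the results to graphs, matroids and codes.

\section{Branch-Width of a Connectivity Function}\label{sec:bw}

Let $V$ be a set of $n\geq2$ elements. A {\em connectivity function} is a function $f:2^V\to\mathbb{Z}$ with the following properties:
\begin{enumerate}
\item $f(\emptyset)=0$;
\item $f(X)=f(V\setminus X)$ for all $X$;
\item $f(X\cup Y)+f(X\cap Y)\leq f(X)+f(Y)$ for all $X,Y$.
\end{enumerate}
Taking $Y=V\setminus X$ shows that $f\geq0$. Hence each of $f(X\cup Y)$, $f(X\cap Y)$ and $f(X\setminus Y)$ is at most $f(X)+f(Y)$. This will be used without comment. A matroid on $V$ with rank function $r$ has the connectivity function $r(X)+r(V\setminus X)-r(V)$.

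A {\em branch-decomposition} is a tree whose nodes have degree $1$ or $3$ and whose leaves are the elements of $V$. It {\em displays} a set if that set consists of the leaves on one side of an edge. Its {\em width} is the largest value of $f$ on a displayed set, and the {\em branch-width} $\bw(f)$ is the least possible width. Every singleton is displayed, so $f(\{v\})\leq\bw(f)$.

A {\em layout} is an ordering of $V$. Its width is the largest value of $f$ on a prefix, and the {\em linear width} $\lw(f)$ is the least possible width. A singleton is the difference of two prefixes. Attaching the elements in order along a path therefore shows that
\begin{equation}\label{eq:bwlw}
\bw(f)\leq\max\Big\{\lw(f),\ \max_v f(\{v\})\Big\}\leq2\lw(f).
\end{equation}

The function $f$ is given by an evaluation oracle. Running time counts oracle calls and arithmetic operations, and all numbers used have length polynomial in $n$ and in the length of the values of $f$. A rational-valued submodular function on $n$ elements can be minimized in time $n^{O(1)}$ \cite[Chapter 45]{S03}. For a vector $x$ indexed by $V$, the notation $x(Z)=\sum_{v\in Z}x(v)$ is used. Logarithms are to base $2$.

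The following standard fact is needed for both the upper and the lower bound.

\begin{lemma}\label{lem:balanced}
Let $\phi:V\to\real_+$ have total $W>0$, with $\phi(v)\leq2W/3$ for all $v$. Every branch-decomposition displays a set $Z$ with $W/3\leq\phi(Z)\leq2W/3$.
\end{lemma}
\begin{proof}
Otherwise each edge can be directed toward a side of weight more than $2W/3$. Some node of the tree has no outgoing edge. By hypothesis it is not a leaf. Its three branches then partition $V$ into sets of weight less than $W/3$, which is impossible.
\end{proof}

\subsection{A polynomial-time approximation}

The next theorem gives the performance of the algorithm. The value of $k$ is not part of the input.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm which, given a connectivity function $f$ and an integer $t\geq1$, finds in time $2^tn^{O(1)}$ a branch-decomposition of width at most
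\begin{equation}\label{eq:main}
9k+\min\left\{\frac{122k^2}{t},\ 12k\sqrt{\frac nt}\right\},\qquad\text{where }k=\bw(f).
\end{equation}
\end{theorem}
\begin{proof}
The algorithm is built from node-flows in Section~\ref{sec:proofmain}.
\end{proof}

\begin{corollary}\label{cor:poly}
A branch-decomposition of width at most $9k+122k^2/\log n$ can be found in polynomial time. Its width is also $O(k\sqrt{n/\log n})$.
\end{corollary}
\begin{proof}
Take $t=\lceil\log n\rceil$.
\end{proof}

\subsection{A matching lower bound}

The quadratic term in \eqref{eq:main} cannot be avoided by an algorithm that sees its input only through an oracle.

\begin{theorem}\label{thm:lower}
Let $1\leq k\leq K$ and $n\geq3K+2$ be integers. Call an $n$-element matroid {\em narrow} if its branch-width and linear width are both at most $k$. Suppose that a randomized algorithm makes at most $q$ rank queries and performs one of the following tasks, with probability at least $2/3$ on each input:
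\begin{enumerate}
\item[(a)] it accepts narrow matroids and rejects matroids of branch-width more than $K$;
\item[(b)] given a narrow matroid, it returns a branch-decomposition or a layout of width at most $K$.
\end{enumerate}
Then
\begin{equation}\label{eq:lower}
q\geq\frac16\exp\left(\frac{k^2}{3K+2}\right)-2 .
\end{equation}
\end{theorem}

\begin{proof}
A uniform matroid is compared with a random narrow matroid. Let $N=2m$ be the even member of $\{3K+1,3K+2\}$, and fix a set $V_0$ of $N$ elements. The remaining $n-N$ elements are loops in all the matroids below.

\begin{enumerate}
\item {\em The uniform matroid.} The bases of $M_0$ are all the $m$-subsets of $V_0$. Its connectivity function is $\min\{|V_0\cap Z|,|V_0\setminus Z|\}$. By Lemma~\ref{lem:balanced}, its branch-width is at least $N/3>K$.

\item {\em The narrow matroids.} Let $\pi$ be an ordering of $V_0$, and let $\pi_j$ be the set of its first $j$ elements. An $m$-set $B\subseteq V_0$ defines the walk
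\[
h_j=2|B\cap\pi_j|-j,\qquad0\leq j\leq N,
\]
which has steps $\pm1$ and starts and ends at $0$. The bases of $M_\pi$ are the sets $B$ whose walk stays in $[-k,k]$.

There is such a walk, since $k\geq1$. These walks are closed under pointwise maximum and minimum, so they are exactly the walks that lie between a lowest and a highest one. The sets of up-steps of all walks between two given walks are the bases of a transversal matroid, called a lattice path matroid \cite{BMN03}. Thus $M_\pi$ is a matroid.

The connectivity of $\pi_j$ in $M_\pi$ is
\[
\max_B|B\cap\pi_j|+\max_B|B\setminus\pi_j|-m=\max_B|B\cap\pi_j|-\min_B|B\cap\pi_j|\leq k,
\]
where $B$ ranges over the bases. A singleton has connectivity at most $1$, so $M_\pi$ is narrow by \eqref{eq:bwlw}.
\end{enumerate}

When $\pi$ is uniformly random, a fixed query is very unlikely to tell $M_\pi$ from $M_0$. This probability is bounded, and \eqref{eq:lower} is deduced, in Appendix~\ref{app:lower}.
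\end{proof}

Together the two theorems determine what polynomially many queries can achieve.

\begin{corollary}\label{cor:tight}
Let $1\leq k\leq n/3$. For $n$-element matroids of branch-width at most $k$, the least width that can be guaranteed with polynomially many rank queries is
\[
\Theta\left(\min\left\{n,\ k+\frac{k^2}{\log n}\right\}\right).
\]
As a function of $n$ alone, the best approximation ratio is $\Theta(\sqrt{n/\log n})$. The constants in the lower bounds depend on the polynomial.
\end{corollary}
\begin{proof}
The upper bounds follow from Corollary~\ref{cor:poly}, since no set has connectivity more than $n$. Suppose that width $K$ is guaranteed. The uniform matroid of rank $k$ has branch-width $k$ by Lemma~\ref{lem:balanced}, so $K\geq k$. Either $3K+2>n$, or Theorem~\ref{thm:lower} gives $k^2/(3K+2)=O(\log n)$. This proves the first lower bound. The second is the case $k=\lceil\sqrt{n\log n}\rceil$.
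\end{proof}

\begin{remark}
The exponents match beyond polynomial time as well. For $10k\leq K\leq(n-2)/3$, the choice $t=\lceil1220k^2/K\rceil$ gives width at most $K$ in time $2^{O(k^2/K)}n^{O(1)}$, while the right side of \eqref{eq:lower} is exponential in $k^2/K$. In particular, the factor $2^{O(k)}$ in the constant-factor approximation of \cite{OS06} is necessary in the oracle model.
\end{remark}

\section{Flows on a Connectivity Function}\label{sec:flow}

Approximation algorithms for tree-width use flows along the paths of a graph. A connectivity function has no edges or paths. The same difficulty arises for wireless networks, and it is met in \cite{RV10} by placing the flow on the nodes. Related flows for linear deterministic networks and polylinking systems appear in \cite{YS10,GIZ12}.

\subsection{A cut condition for demands}

The definitions of \cite{RV10} are recalled first.

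{\em Layers and capacities:} The nodes are partitioned into layers $\mc O_1=\{s\},\mc O_2,\ldots,\mc O_L=\{d\}$. For each $l<L$ there is a capacity $\rho_l(U,T)\geq0$, defined for $U\subseteq\mc O_l$ and $T\subseteq\mc O_{l+1}$. It is non-decreasing in both arguments, it vanishes when either argument is empty, and it is {\em bisubmodular}:
\[
\rho_l(U_1\cup U_2,T_1\cap T_2)+\rho_l(U_1\cap U_2,T_1\cup T_2)\leq\rho_l(U_1,T_1)+\rho_l(U_2,T_2).
\]

{\em Node-flow:} A node-flow is a non-negative function $\phi$ on the nodes with $\phi(s)=\phi(d)$ and $\phi(T)-\phi(\mc O_l\setminus U)\leq\rho_l(U,T)$ for all $l,U,T$. Theorem 4 of \cite{RV10}, which is proved by polymatroid intersection, states that
\begin{equation}\label{eq:mfmc}
\max_\phi\phi(s)=\min_{\Omega:\ s\in\Omega,\ d\notin\Omega}\ \sum_{l=1}^{L-1}\rho_l(\Omega\cap\mc O_l,\ \mc O_{l+1}\setminus\Omega).
\end{equation}

A connectivity function provides such a capacity between any two disjoint subsets of $V$. As in \cite{OS06}, let
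\[
\rho(U,T)=\min\{f(Z):U\subseteq Z\subseteq V\setminus T\}
\]
for disjoint $U,T\subseteq V$. One submodular minimization evaluates $\rho$. The function is non-decreasing, and the choices $Z=\emptyset$ and $Z=V$ show that it vanishes when $U$ or $T$ is empty. It is also bisubmodular: if $Z_i$ attains $\rho(U_i,T_i)$, then $Z_1\cup Z_2$ is admissible for $(U_1\cup U_2,T_1\cap T_2)$ and $Z_1\cap Z_2$ is admissible for $(U_1\cap U_2,T_1\cup T_2)$.

{\em Demands:} A demand is a vector $x\in\mathbb Q^V$ with $x(V)=0$. Let $P$ and $Q$ be the sets on which $x$ is positive and negative, respectively. Form the four layers $\{s\},P,Q,\{d\}$, with capacities
\[
\rho_1(\{s\},U)=x(U),\qquad\rho_2(U,T)=\rho(U,T),\qquad\rho_3(T,\{d\})=-x(T).
\]
The demand is {\em routable} if there is a node-flow with $\phi(s)=x(P)$. The zero demand is routable.

\begin{proposition}\label{prop:route}
A demand $x$ is routable if and only if $x(Z)\leq f(Z)$ for all $Z\subseteq V$. In polynomial time one can either confirm this or find a set $Z$ with $x(Z)>f(Z)$.
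\end{proposition}
\begin{proof}
By \eqref{eq:mfmc}, the maximum flow is the minimum of
\[
x(P\setminus U)+f(Z)-x(Q\setminus T)
\]
over $U\subseteq P$, $T\subseteq Q$ and $U\subseteq Z\subseteq V\setminus T$. For fixed $Z$ the best choice is $U=P\cap Z$ and $T=Q\setminus Z$. So the maximum flow equals $x(P)+\min_Z\{f(Z)-x(Z)\}$. The function $f-x$ vanishes at $\emptyset$ and is submodular, which gives both claims.
\end{proof}

The next proposition distributes the value of a cut over the elements on one side of it. The vector $\phi$ may be viewed as the supply of a maximum flow from $A$ to $B$. Since it is integral, it is supported on at most $f(B)$ elements, whatever the size of $A$.

\begin{proposition}\label{prop:boundary}
Let $B\subseteq V$ and $A=V\setminus B$. In polynomial time one can find $\phi:V\to\mathbb Z_+$, vanishing on $B$, such that
\begin{equation}\label{eq:boundary}
\phi(A)=f(B)\qquad\text{and}\qquad\phi(U)\leq f(U)\quad\text{for all }U\subseteq A.
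\end{equation}
\end{proposition}
\begin{proof}
The function $r(U)=\rho(U,B)$ on the subsets of $A$ is integral, non-decreasing and submodular. It satisfies $r(\emptyset)=0$, $r(U)\leq f(U)$ and $r(A)=f(A)=f(B)$. Edmonds' greedy rule is applied to it. Write $A=\{a_1,\ldots,a_p\}$ and $A_i=\{a_1,\ldots,a_i\}$, and put $\phi(a_i)=r(A_i)-r(A_{i-1})$. Then $\phi(A)=r(A)$. For $a_i\in U$, submodularity gives $\phi(a_i)\leq r(U\cap A_i)-r(U\cap A_{i-1})$. Summing over $U$ gives $\phi(U)\leq r(U)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}: A Branch-Decomposition from Flows}\label{sec:proofmain}

The demands will be formed from the following list of sign patterns.

\begin{lemma}\label{lem:signs}
Given a nonempty finite set $S$ and an integer $t\geq1$, let $b=\lceil|S|/t\rceil$. In time $2^t|S|^{O(1)}$ one can list a family $\mc F\subseteq\{-1,1\}^S$ such that
\[
\max_{\sigma\in\mc F}\ \sum_{v\in S}\sigma(v)y(v)\geq\frac{\|y\|_1}{\sqrt{3b}}\qquad\text{for all }y\in\real^S.
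\]
\end{lemma}
\begin{proof}
See Appendix~\ref{app:signs}.
\end{proof}

Let $k=\bw(f)$. For the purpose of the analysis, put
\[
K=8k+\min\big\{122k^2/t,\ 12k\sqrt{n/t}\big\}.
\]
Consider a set $B$ with $W=f(B)>0$, and let $A=V\setminus B$. Let $\phi$ be given by Proposition~\ref{prop:boundary}, let $S$ be its support, and let $\mc F$ and $b$ be as in Lemma~\ref{lem:signs}. Note that $|S|\leq\min\{W,n\}$. For $\sigma\in\mc F$ define
\[
\bar\sigma=\frac1W\sum_{v\in S}\sigma(v)\phi(v),\qquad x_\sigma(v)=\frac{\sigma(v)-\bar\sigma}{2}\,\phi(v)\quad(v\in S),
\]
and let $x_\sigma$ vanish outside $S$. Then $x_\sigma(V)=0$. Since $|\bar\sigma|\leq1$, also $|x_\sigma(v)|\leq\phi(v)$ for all $v$. The vectors $x_\sigma$ are called the {\em test demands} of $B$.

\begin{lemma}\label{lem:split}
If $x_\sigma(Z)>f(Z)$ for a test demand of $B$, then $B\cap Z$ and $B\setminus Z$ are nonempty, and $f$ is smaller than $f(B)$ on both.
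\end{lemma}
\begin{proof}
By submodularity, symmetry and \eqref{eq:boundary},
\[
f(B)+f(Z)=f(A)+f(Z)\geq f(A\cup Z)+f(A\cap Z)\geq f(B\setminus Z)+\phi(Z).
\]
Since $\phi(Z)\geq x_\sigma(Z)>f(Z)$, it follows that $f(B\setminus Z)<f(B)$. Further,
\[
\phi(V\setminus Z)\geq-x_\sigma(V\setminus Z)=x_\sigma(Z)>f(V\setminus Z),
\]
so the same argument applied to $V\setminus Z$ gives $f(B\cap Z)<f(B)$. In particular neither part equals $B$, and so neither is empty.
\end{proof}

\begin{lemma}\label{lem:certify}
If all the test demands of $B$ are routable, then $f(B)\leq K$.
\end{lemma}
\begin{proof}
By \eqref{eq:boundary}, $\phi(v)\leq f(\{v\})\leq k$ for all $v$. If some $\phi(v)$ exceeds $2W/3$, then $W<3k/2$ and the claim holds. Otherwise, Lemma~\ref{lem:balanced} applied to an optimal branch-decomposition gives a set $Z$ with
\[
f(Z)\leq k\qquad\text{and}\qquad p=\phi(Z)/W\in[1/3,2/3].
\]
For $v\in S$ let $y(v)=(1-p)\phi(v)$ if $v\in Z$, and $y(v)=-p\,\phi(v)$ if $v\notin Z$. Then
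\[
x_\sigma(Z)=\frac12\sum_{v\in S}\sigma(v)y(v)\qquad\text{and}\qquad\|y\|_1=2p(1-p)W\geq\frac{4W}{9}.
\]
Proposition~\ref{prop:route} and Lemma~\ref{lem:signs} now give
\[
k\geq f(Z)\geq\max_{\sigma\in\mc F}x_\sigma(Z)\geq\frac{2W}{9\sqrt{3b}},
\]
and hence $W^2\leq61k^2b$. If $|S|\leq t$, then $b=1$ and $W\leq8k$. If $|S|>t$, then $b\leq2|S|/t$, so that
\[
W^2\leq\frac{122k^2}{t}\min\{W,n\}.
\]
In this case $W\leq122k^2/t$ and $W\leq12k\sqrt{n/t}$.
\end{proof}

{\em The algorithm:} Begin with $B=V$. Each set $B$ with at least two elements is split into two nonempty parts by one of the following rules, and the parts are treated recursively.
\begin{enumerate}
\item If $f(B)=0$, or if all the test demands of $B$ are routable, choose any $v\in B$ and split $B$ into $\{v\}$ and $B\setminus\{v\}$.
\item Otherwise, find $\sigma$ and $Z$ with $x_\sigma(Z)>f(Z)$, and split $B$ into $B\cap Z$ and $B\setminus Z$.
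\end{enumerate}

Every set produced has value at most $K+k$, by induction. This is true of $V$. Under the first rule $f(B)\leq K$ by Lemma~\ref{lem:certify}, so both parts have value at most $f(B)+f(\{v\})\leq K+k$. Under the second rule both parts have smaller value than $B$, by Lemma~\ref{lem:split}.

The sets form a rooted binary tree whose leaves are the singletons. Suppressing the root gives a branch-decomposition that displays only these sets and their complements. Its width is at most $K+k$, which is \eqref{eq:main}. There are $n-1$ splits, and each takes time $2^tn^{O(1)}$ by Propositions~\ref{prop:route} and~\ref{prop:boundary} and Lemma~\ref{lem:signs}. The proof of Theorem~\ref{thm:main} is complete.

\section{Generalization to linear layouts}\label{sec:linear}

The usual conversion of a branch-decomposition into a layout loses a factor $\log n$ (see \cite{Oum17}), so it does not give a bound in terms of the optimum alone. For the path-width of graphs this loss was removed in \cite{GJNW}. The next theorem removes it for every connectivity function.

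\begin{theorem}\label{thm:linear}
Given a connectivity function $f$ and a branch-decomposition of width $w$, a layout of width at most
\[
7w\min\{2\lw(f),\ \log n\}
\]
can be found in deterministic polynomial time.
\end{theorem}
\begin{proof}
The proof is an induction on the target width. It finds the minimal pieces that cannot be laid out with a smaller target, and shows that these divide the ground set into consecutive layers. It is carried out in Appendix~\ref{app:linear}.
\end{proof}

\begin{corollary}\label{cor:linear}
Let $k=\bw(f)$ and $\ell=\lw(f)$. A layout of width $O(k\ell)$, and hence of width $O(\ell^2)$, can be found in deterministic polynomial time.
\end{corollary}
\begin{proof}
Corollary~\ref{cor:poly} and Theorem~\ref{thm:linear} give width at most
\[
7\left(9k+\frac{122k^2}{\log n}\right)\min\{2\ell,\log n\}\leq126k\ell+854k^2,
\]
and $k\leq2\ell$ by \eqref{eq:bwlw}.
\end{proof}

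By Theorem~\ref{thm:lower}, any guarantee for layouts that is obtained with polynomially many queries is $\Omega(\min\{n,\ell^2/\log n\})$. So the exponent $2$ in Corollary~\ref{cor:linear} is optimal in the oracle model, although a factor $\log n$ remains between the bounds.

\section{Special cases}\label{sec:special}

\subsection{Graphs}

Let $G$ be a graph with vertex set $V$. The {\em cut-rank} of $X\subseteq V$ is the rank over $\mathbb F_2$ of the submatrix of the adjacency matrix with rows $X$ and columns $V\setminus X$. This is also the value of the cut $X$ in the linear deterministic network whose transfer matrix is the adjacency matrix. Cut-rank is a connectivity function \cite{OS06}, and it is evaluated by Gaussian elimination. Its branch-width and linear width are the {\em rank-width} and the {\em linear rank-width} of $G$. Corollaries~\ref{cor:poly} and~\ref{cor:linear} therefore give the following.

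\begin{corollary}
Given an $n$-vertex graph of rank-width $k$ and linear rank-width $\ell$, one can find in deterministic polynomial time a rank-decomposition of width at most $9k+122k^2/\log n$ and a layout of width $O(k\ell)$.
\end{corollary}

For example, the approximation ratio is polylogarithmic in $n$ whenever the rank-width is.

\subsection{Matroids and linear codes}

The linear width of a matroid is called its {\em path-width}. All the results above apply to a matroid given by a rank oracle, and no representation is needed.

Let $\mc C$ be a linear code over a finite field, and consider the matroid of the columns of a generator matrix. The dimension of the state space of the minimal trellis of $\mc C$ at depth $j$ is the connectivity of the first $j$ coordinates. The {\em trellis-width} of $\mc C$ is the largest of these dimensions, minimized over all permutations of the coordinates. It equals the path-width of the matroid \cite{Kas08}.

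\begin{corollary}
Given a generator matrix of a linear code of trellis-width $\ell$, one can find in deterministic polynomial time a permutation of the coordinates for which every state space of the minimal trellis has dimension $O(\ell^2)$.
\end{corollary}

\section{Conclusion}

In this paper, node-flows were used to approximate the branch-width and the linear width of any connectivity function in polynomial time, with a width at most quadratic in the optimum. For branch-width the guarantee is optimal in the oracle model up to a constant factor, and for linear width its exponent is optimal. The lower bound does not apply to an algorithm that is handed a graph or a matrix. Whether such an algorithm can do better for rank-width is left open.

\appendix

\section{Query Analysis for Theorem \ref{thm:lower}}\label{app:lower}

Loops do not affect ranks, so it is enough to consider queries $X\subseteq V_0$. For each $X$ fix an $m$-set $B_X\subseteq V_0$, with $B_X\supseteq X$ if $|X|\leq m$ and $B_X\subseteq X$ otherwise. If $B_X$ is a basis of $M_\pi$, then $X$ has rank $\min\{|X|,m\}$ in $M_\pi$, as it does in $M_0$.

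Let $\pi$ be uniformly random. The walk of $B_X$ is then uniform among the $\binom{2m}{m}$ walks from $0$ to $0$. Put $a=k+1$, and note that $a\leq(3K+1)/2\leq m$. By the reflection principle, the walk reaches height $a$ with probability
\[
\frac{\binom{2m}{m+a}}{\binom{2m}{m}}=\prod_{i=1}^a\left(1-\frac{a}{m+i}\right)\leq\left(1-\frac aN\right)^a\leq e^{-k^2/N}.
\]
The same holds for height $-a$. Hence the two matroids disagree on $X$ with probability at most $\delta=2e^{-k^2/N}$.

Fix the random choices of the algorithm and consider its run on $M_0$. The queries of this run do not depend on $\pi$. With probability at least $1-q\delta$ they all receive the same answers from $M_\pi$, and then the two runs are identical. After averaging over the random choices, the acceptance probabilities on $M_0$ and on the random $M_\pi$ differ by at most $q\delta$. For task (a) this gives $q\delta\geq1/3$.

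For task (b), a test is appended to the algorithm. Reject if the output is neither a branch-decomposition nor a layout. Otherwise choose a displayed set or a prefix $Z$ with $N/3\leq|Z\cap V_0|\leq2N/3$, using Lemma~\ref{lem:balanced} in the first case. Query the ranks of $Z$ and its complement, and accept if their sum is at most $m+K$. The matroid $M_0$ is never accepted, and each $M_\pi$ is accepted with probability at least $2/3$. So $(q+2)\delta\geq2/3$.

Since $N\leq3K+2$, inequality \eqref{eq:lower} follows in both cases.

\section{Proof of Lemma \ref{lem:signs}}\label{app:signs}

The proof combines the fourth moment method \cite{Ber97} with a division of the coordinates into blocks, as in the tail estimates of \cite{MS90}.

Let $q$ be the power of two with $|S|<q\leq2|S|$, and identify $S$ with a subset of $\mathbb F_q$. Let $\chi:\mathbb F_q\to\{-1,1\}$ take each value equally often. For a uniformly random polynomial $p$ over $\mathbb F_q$ of degree at most $3$, the signs $\epsilon(v)=\chi(p(v))$ are uniform and $4$-wise independent, by interpolation.

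Partition $S$ into at most $t$ blocks $S_j$ of size at most $b$. Let $\mc F$ consist of all vectors obtained from one of the $q^4$ vectors $\epsilon$ by negating some of the blocks. There are at most $16\cdot2^t|S|^4$ of them.

Given $y$, let $y_j$ be its restriction to $S_j$, and let $X_j=\sum_{v\in S_j}\epsilon(v)y(v)$. By $4$-wise independence,
\[
\E X_j^2=\|y_j\|_2^2\qquad\text{and}\qquad\E X_j^4\leq3\|y_j\|_2^4 .
\]
H\"older's inequality gives $\E X_j^2\leq(\E|X_j|)^{2/3}(\E X_j^4)^{1/3}$. Therefore
\[
\E|X_j|\geq\frac{\|y_j\|_2}{\sqrt3}\geq\frac{\|y_j\|_1}{\sqrt{3b}} .
\]
So some $\epsilon$ satisfies $\sum_j|X_j|\geq\|y\|_1/\sqrt{3b}$. Negating the blocks on which $X_j<0$ gives the required $\sigma$.

\section{Proof of Theorem \ref{thm:linear}}\label{app:linear}

The induction is carried out for submodular functions that need not be symmetric.

\subsection{Components and contraction}

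Let $g:2^E\to\mathbb Z$ be submodular, with $g(\emptyset)=0$. For disjoint sets $P,Q$ define
\[
I(P;Q)=g(P)+g(Q)-g(P\cup Q).
\]
By submodularity, $I$ is non-negative and non-decreasing in both arguments. For each $X\subseteq E$, the map $Z\mapsto I(Z;X\setminus Z)$ is a connectivity function on $X$. For $X=E$ it is denoted by $\lambda$.

A set $C\subseteq X$ is a {\em separator} of $X$ if $I(C;X\setminus C)=0$. The separators are the zeros of a connectivity function, so they are closed under union, intersection and complement in $X$. The minimal nonempty separators thus partition $X$. They are called its {\em components}, and $X$ is {\em connected} if it has exactly one. The components can be found in polynomial time, since one submodular minimization decides whether some separator contains a given element and omits another. A set $Z$ {\em splits} $X$ if $X\cap Z$ and $X\setminus Z$ are both nonempty.

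For $Y\subseteq E$, the {\em contraction} of $g$ onto $Y$ is the submodular function
\[
g_Y(Z)=g(Z\cup(E\setminus Y))-g(E\setminus Y),\qquad Z\subseteq Y.
\]
Its connectivity function is $\lambda_Y(Z)=g_Y(Z)+g_Y(Y\setminus Z)-g_Y(Y)$. Note that $(g_Y)_{Y'}=g_{Y'}$ for $Y'\subseteq Y$.

\begin{lemma}\label{lem:facts}
The following statements hold.
\begin{enumerate}
\item[(i)] The components of $X$ are connected. No separator of $X$ splits a connected subset of $X$.
\item[(ii)] If $C$ is a separator of $X$ and $S\subseteq X$, then $\lambda(S\cap C)\leq\lambda(S)$. In particular $\lambda(C)\leq\lambda(X)$.
\item[(iii)] If $X=E\setminus Y$, then $\lambda(Z)\geq\lambda_Y(Z\cap Y)+I(Z\cap X;X\setminus Z)$ for all $Z\subseteq E$.
\item[(iv)] If $Z\subseteq Y$, then $\lambda(Z)\leq\lambda_Y(Z)+\lambda(Y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
See Appendix~\ref{app:facts}.
\end{proof}

An {\em $\omega$-tree} on a set $N\subseteq E$ is a recursive splitting of $N$ into two nonempty parts, down to singletons, in which every set that occurs (including $N$) has $\lambda\leq\omega$. The theorem will follow from the next statement.

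\begin{proposition}\label{prop:layout}
There is a procedure which, given $g$, an $\omega$-tree on $E$ and an integer $h\geq0$, either returns a layout of $E$ whose width with respect to $\lambda$ is at most $7\omega\min\{h,\log|E|\}$, or fails. It fails only if $h<\lw(\lambda)$ and $h<\log|E|$. Its running time is polynomial in $|E|$.
\end{proposition}

To deduce Theorem~\ref{thm:linear}, take $E=V$ and $g=f$, so that $\lambda=2f$. Rooting the given decomposition at the midpoint of an edge yields an $\omega$-tree with $\omega=2w$. Run the procedure for $h=0,1,2,\ldots$ until it succeeds. This happens for some $h\leq\min\{2\lw(f),\lceil\log n\rceil\}$. The width of the layout with respect to $f$ is then at most $7w\min\{2\lw(f),\log n\}$.

\subsection{The procedure}

Proposition~\ref{prop:layout} is proved by induction on $h$. If $|E|=1$, the only layout is returned. Let $|E|\geq2$ and $h=0$. If $\lambda$ vanishes on all singletons, then it vanishes everywhere, and any layout is returned. Otherwise $\lw(\lambda)>0$ by \eqref{eq:bwlw}, and the procedure fails. From now on $|E|\geq2$ and $h\geq1$.

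{\em Step 1: A hierarchy of connected sets.} A rooted tree $\mc H$ of subsets of $E$ is built. Its root is $E$, its leaves are the singletons, and each other node, as well as the root, is partitioned by an ordered list of children. It has the following properties:
\begin{enumerate}
\item[(H1)] every node has $\lambda\leq\omega$, and every node other than the root is connected;
\item[(H2)] a child has at most half the size of its parent;
\item[(H3)] the union of any initial segment of the children of a node has $\lambda\leq2\omega$.
\end{enumerate}

Each node $N$ is given an $\omega$-tree, starting with $N=E$. If $|N|\geq2$, descend in this tree from $N$ to a singleton, always entering a largest part. In reverse order, this gives sets $R_1\subset\cdots\subset R_p=N$. Put $R_0=\emptyset$ and $S_j=R_j\setminus R_{j-1}$. Each $S_j$ occurs in the $\omega$-tree and has size at most $|N|/2$. The children of $N$ are the components of $S_1$, followed by those of $S_2$, and so on.

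Let $C$ be a component of $S_j$. Intersect the sets of the $\omega$-tree that lie in $S_j$ with $C$, and discard empty sets and repetitions. By Lemma~\ref{lem:facts}(ii) the result is an $\omega$-tree on $C$. So the construction can be continued, and (H1) and (H2) hold. An initial segment of the children has union $R_{j-1}\cup C'$, where $C'$ is a separator of $S_j$. Lemma~\ref{lem:facts}(ii) then gives (H3).

{\em Step 2: Recursive calls.} For each node $Y\neq E$ of $\mc H$, the procedure is called on $g_Y$ with parameter $h-1$. The $\omega$-tree of $Y$ is valid for this call, because $\lambda_Y\leq\lambda$ on the subsets of $Y$ by Lemma~\ref{lem:facts}(iii). The node $Y$ is {\em heavy} if the call fails. By induction and integrality, a heavy node has $\lw(\lambda_Y)\geq h$. Let $Y_1,\ldots,Y_m$ be the inclusion-minimal heavy nodes. They are connected and pairwise disjoint, and none is a singleton.

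A node is {\em marked} if it is the root or contains some $Y_i$. A {\em block} is an unmarked child of a marked node. The leaves are unmarked and the ancestors of a marked node are marked, so the blocks partition $E$. Every heavy node is marked. Hence each block $B$ has received a layout, and by (H2) its width with respect to $\lambda_B$ is at most
\begin{equation}\label{eq:blockwidth}
7\omega\big(\min\{h,\log|E|\}-1\big).
\end{equation}

{\em Step 3: Ordering the heavy nodes.} For each $i$ and each component $C$ of $E\setminus Y_i$, let
\[
J(C)=\{j:Y_j\subseteq C\}.
\]
An ordering of $\{1,\ldots,m\}$ is sought in which all the sets $J(C)$ are intervals. This is the consecutive-ones problem, for which a polynomial-time algorithm finds an ordering or reports that there is none \cite{BL76}. If there is none, the procedure fails.

{\em Step 4: Ordering the blocks.} Otherwise the blocks are ordered as in Lemma~\ref{lem:order} below, and their layouts are concatenated.

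\subsection{Analysis}

If $h\geq\log|E|$, then by (H2) and induction no node is heavy, and the procedure does not fail. The other condition for success is given by the next lemma. It adapts the classical three-branch argument for path-width (see \cite{GJNW}).

\begin{lemma}\label{lem:sound}
If $\lw(\lambda)\leq h$, then the ordering sought in Step 3 exists.
\end{lemma}
\begin{proof}
Fix a layout of $E$ of width at most $h$. It induces a layout of each $Y_i$, so it has a prefix $Z_i$ with $\lambda_{Y_i}(Z_i\cap Y_i)\geq h$. Since $h\geq1$, the set $Z_i$ splits $Y_i$. Since $\lambda(Z_i)\leq h$, Lemma~\ref{lem:facts}(iii) shows that $Z_i\setminus Y_i$ is a separator of $E\setminus Y_i$. Thus $Z_i$ splits no connected set that is disjoint from $Y_i$. In particular the prefixes $Z_i$ are distinct. Renumber so that $Z_1\subset\cdots\subset Z_m$.

Let $C$ be a component of $E\setminus Y_i$, and let $p<j<q$ with $p,q\in J(C)$. The set $Z_j$ meets $Y_p$, because it contains $Z_p$. It omits an element of $Y_q$, because it is contained in $Z_q$. So $Z_j$ splits the connected set $C$, and $C$ must meet $Y_j$. It follows that $j\neq i$. Then $Y_j$ is a connected subset of $E\setminus Y_i$ that meets $C$, so $Y_j\subseteq C$. Hence $J(C)$ is an interval.
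\end{proof}

\begin{lemma}\label{lem:order}
If Step 3 succeeds, the blocks can be ordered in polynomial time so that the union of every initial segment has $\lambda\leq6\omega$.
\end{lemma}
\begin{proof}
If $m=0$, the blocks are the children of the root, and (H3) applies. Let $m\geq1$, and number the $Y_i$ in the order found in Step 3.

{\em Layers.} Let $P_i$ be the union of $Y_i$ and those components of $E\setminus Y_i$ that contain some $Y_j$ with $j<i$. Let $P_0=\emptyset$ and $P_{m+1}=E$. The set $E\setminus P_i$ is a separator of $E\setminus Y_i$. So by Lemma~\ref{lem:facts}(ii) and symmetry,
\begin{equation}\label{eq:Pi}
\lambda(P_i)\leq\lambda(Y_i)\leq\omega\qquad(1\leq i\leq m).
\end{equation}
For a component $C$ of $E\setminus Y_i$, the interval $J(C)$ omits $i$, so it cannot contain indices on both sides of $i$. With Lemma~\ref{lem:facts}(i), this gives the following property.
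\begin{quote}
$(*)$ A connected set disjoint from $Y_i$ is either contained in $P_i$ or disjoint from $P_i$. The first holds if it contains some $Y_j$ with $j<i$, and the second if it contains some $Y_j$ with $j>i$.
\end{quote}

For $1\leq i<m$, property $(*)$ shows that $Y_{i+1}$ is disjoint from $P_i$. Also, $P_i$ is a union of connected sets, each containing some $Y_j$ with $j\leq i$. Applying $(*)$ with index $i+1$ to these sets gives $P_i\subseteq P_{i+1}$. So the layers $D_i=P_i\setminus P_{i-1}$, $1\leq i\leq m+1$, partition $E$.

A block is connected, and it is either contained in $Y_i$ or disjoint from $Y_i$. By $(*)$ no $P_i$ splits a block. Hence each layer is a union of blocks.

Call $Y_{i-1}$ and $Y_i$ the {\em ends} of $D_i$; the first and the last layer have only one end. A marked node $N$ that contains no end of $D_i$ is disjoint from $D_i$. Indeed, $N$ is not the root, so it is connected and contains some $Y_j$ with $j\notin\{i-1,i\}$. Two nodes of $\mc H$ are nested or disjoint, so $N$ is disjoint from the ends. By $(*)$, $N\subseteq P_{i-1}$ if $j<i-1$, and $N\cap P_i=\emptyset$ if $j>i$.

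{\em Order within a layer.} For a node $N\supseteq Y_j$, the {\em sweep} of $N$ from $Y_j$ is the following list. It begins with the children of $Y_j$. It continues with the other children of the parent of $Y_j$, then the other children of the grandparent, and so on up to $N$. Each group is taken in its given order. The entries partition $N$. Each is a child of a marked node, and none contains $Y_j$. The union of an initial segment is either as in (H3), or is the union of a node and a set as in (H3). It therefore has $\lambda\leq3\omega$.

A list $\mc L_i$ is now assigned to each layer. If $D_i$ has one end, $\mc L_i$ is the sweep of $E$ from that end. Otherwise, let $N'$ be the entry of the sweep of $E$ from $Y_i$ that contains $Y_{i-1}$. Then $\mc L_i$ is the sweep of $N'$ from $Y_{i-1}$, followed by the sweep of $E$ from $Y_i$ with the entry $N'$ omitted. In both cases the entries partition $E$, and the union $F$ of any initial segment satisfies
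\begin{equation}\label{eq:F}
\lambda(F)\leq\omega+3\omega=4\omega.
\end{equation}
Every entry of $\mc L_i$ is a child of a marked node and contains no end of $D_i$. So it is either a block, or a marked node disjoint from $D_i$. Hence all the blocks in $D_i$ are entries of $\mc L_i$.

Take the layers in the order $D_1,\ldots,D_{m+1}$, and take the blocks of $D_i$ in the order of $\mc L_i$. The union of an initial segment of the blocks has the form $P_{i-1}\cup(P_i\cap F)$, with $F$ as in \eqref{eq:F}. By \eqref{eq:Pi} and \eqref{eq:F}, its value is at most $\omega+\omega+4\omega$.
\end{proof}

{\em Width.} A prefix of the layout in Step 4 is the union of an initial segment of the blocks and a prefix $Z$ of the next block $B$. By Lemma~\ref{lem:order}, Lemma~\ref{lem:facts}(iv), (H1) and \eqref{eq:blockwidth}, its value is at most
\[
6\omega+\lambda(Z)\leq7\omega+\lambda_B(Z)\leq7\omega\min\{h,\log|E|\}.
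\]

{\em Running time.} Every function in the recursion is a contraction of $g$, so it is evaluated by two calls to $g$. Apart from its recursive calls, a call takes polynomial time. A call on $e\geq2$ elements generates at most $e^3$ calls in all, by induction. Indeed, the nodes of $\mc H$ at depth $j$ are disjoint and have size at most $e/2^j$, so the number of calls is at most
\[
1+\sum_{Y\in\mc H,\ Y\neq E}|Y|^3\leq1+e^3\sum_{j\geq1}4^{-j}\leq e^3 .
\]
This establishes Proposition~\ref{prop:layout}, and with it Theorem~\ref{thm:linear}.

\section{Proof of Lemma \ref{lem:facts}}\label{app:facts}

Let $C$ be a separator of $X$, and let $S\subseteq X$. Monotonicity of $I$ gives $I(S\cap C;S\setminus C)\leq I(C;X\setminus C)=0$, that is,
\begin{equation}\label{eq:additive}
g(S)=g(S\cap C)+g(S\setminus C).
\end{equation}

\begin{enumerate}
\item[(i)] By \eqref{eq:additive}, $S\cap C$ is a separator of $S$, so $C$ does not split $S$ if $S$ is connected. Next, let $C$ be a component of $X$ and let $C'$ be a separator of $C$. Then
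\[
g(X)=g(C')+g(C\setminus C')+g(X\setminus C)\geq g(C')+g(X\setminus C').
\]
So $C'$ is a separator of $X$, and by minimality it is $\emptyset$ or $C$.

\item[(ii)] Submodularity gives $g(E\setminus(S\cap C))\leq g(E\setminus S)+g(S\setminus C)$. Add $g(S\cap C)-g(E)$ to both sides and use \eqref{eq:additive}.

\item[(iii)] Submodularity, applied to the pairs $(Z,X)$ and $(E\setminus Z,X)$, gives
\begin{align*}
g(Z)&\geq g(Z\cap X)+g_Y(Z\cap Y),\\
g(E\setminus Z)&\geq g(X\setminus Z)+g_Y(Y\setminus Z).
\end{align*}
Add these and subtract $g(E)=g(X)+g_Y(Y)$.

\item[(iv)] With $X=E\setminus Y$, the definitions give
\[
\lambda_Y(Z)=g(Z\cup X)+g(E\setminus Z)-g(X)-g(E).
\]
Therefore $\lambda(Z)-\lambda_Y(Z)=I(Z;X)\leq I(Y;X)=\lambda(Y)$.
\end{enumerate}

\end{document}
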